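\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
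\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\rd}{\sideset{}{^{\mathrm{rd}}}\bigoplus}

\begin{document}

\title{Higher Orbital Integrals, Jump Relations, and the Cyclic Cohomology of the Harish-Chandra Schwartz Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a real reductive group. Song and Tang constructed cyclic cocycles on the Harish-Chandra Schwartz algebra of $G$ that detect the $K$-theory of the reduced group $C^*$-algebra. We extend their construction to all degrees and prove that it then produces every continuous Hochschild cohomology class and, with the periodicity operator, every cyclic one. Higher orbital integrals map the Hochschild homology isomorphically onto a space of vector-valued functions on the Cartan subgroups, defined by jump relations. Their Fourier transforms identify it with a space of Schwartz differential forms on the tempered dual. For connected $G$, we deduce a description of the periodic cyclic cohomology and of its pairing with $K$-theory.
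\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be the group of real points of a connected reductive group over $\R$, and let $\cS(G)$ be its Harish-Chandra Schwartz algebra. For a regular element $x$ of a Cartan subgroup $J$, the normalized orbital integral
\[
\cO^G_x(f)=|D^G(x)|^{1/2}\int_{G/J}f(gxg^{-1})\,d\dot g
\]
is a continuous trace on $\cS(G)$; here $D^G$ is the Weyl discriminant. These traces span a weakly dense subspace of all continuous traces. Harish-Chandra \cite{HC75} found relations between their jumps on one Cartan subgroup and their values on the neighboring ones. Shelstad \cite{Sh} and Bouaziz \cite{Bo} showed that such relations characterize the stable orbital integrals of Schwartz functions and the orbital integrals of test functions, respectively. All of these are statements about Hochschild homology in degree zero.

Song and Tang \cite{ST} carried orbital integrals into higher degree. To a parabolic subgroup $P=MAN$ and $x\in M$ they attached a cyclic cocycle $\Phi_{P,x}$ of degree $\dim A$. For the parabolic subgroup $P_\circ$ that belongs to the most compact Cartan subgroup, they computed the Fourier transforms of these cocycles and their pairing with $K_*(C^*_r(G))$. Hochs, Song and Tang \cite{HST} proved an index formula for the pairing, and showed that it vanishes for the other classes of Levi factors and for non-elliptic $x$. So $K$-theory sees only one Cartan subgroup and one degree. Song and Tang point out that their construction should extend to a larger class of Hochschild cocycles, and they ask how the corresponding currents on the tempered dual are related to Plancherel theory. In this paper we construct that class, prove that it is complete, and determine the relations among its members.

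The group $G=\R^m$ shows what to expect. Consider the map
\[
f_0\otimes\dots\otimes f_q\longmapsto \frac1{q!}\,f_0*(xf_1)*\dots*(xf_q)\in\cS(\R^m)\otimes\Lambda^q\C^m ,
\]
where the vector parts are multiplied by the exterior product. Its Fourier transform is the Hochschild--Kostant--Rosenberg map, so it is an isomorphism on Hochschild homology. Connes' operator $B$ becomes $F\mapsto x\wedge F$. The periodic theory therefore retains only the value at $x=0$ in degree $m$, and this value is the cocycle of Song and Tang.

For general $G$, let $P=LN$ be a parabolic subgroup. We replace $x$ by the homomorphism $H_L$ from $L$ to the Lie algebra $\ka_L$ of its split component. In Definition \ref{def:cP} we attach to a Hochschild $q$-chain $c$ a \emph{higher constant term}
\[
c_P\in\cS(L)\otimes\Lambda^q_L,\qquad \Lambda_L^q=\Lambda^q(\ka_L\otimes\C).
\]
An invariant tempered distribution $D$ on $\cS(L)\otimes\Lambda^q_L$ gives a cochain $\Phi_{P,D}(c)=D(c_P)$. We call $D$ \emph{closed} if $D(H_L\wedge\,\cdot\,)=0$.

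\medskip
\noindent{\bf Theorem I.} {\em (Theorems \ref{thm:cocycle} and \ref{thm:all}) Each $\Phi_{P,D}$ is a continuous Hochschild cocycle on $\cS(G)$, and it is cyclic if $D$ is closed. Conversely, every continuous Hochschild cocycle is cohomologous to a finite sum of cocycles $\Phi_{P,D}$. Every continuous cyclic cocycle is cohomologous to a finite sum of cocycles $S^k\Phi_{P,D}$ with $D$ closed, where $S$ is the periodicity operator.}
\medskip

The Fourier transform of $c_P$ is a differential form on the tempered dual. Let $\sigma$ run over the discrete series representations of Levi subgroups, up to association. Let $V_\sigma$ be the space of continuous parameters, $W_\sigma$ the intertwining group, and $R_\sigma$ the $R$-group. For $r\in R_\sigma$, let $Z_{\sigma,r}$ be the centralizer of $r$ in $W_\sigma$.

\medskip
\noindent{\bf Theorem II.} {\em (Theorem \ref{thm:spectral} and Lemma \ref{lem:compare}) Evaluation of tempered virtual characters on higher constant terms gives an isomorphism of Fr\'echet spaces
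\[
HH_q(\cS(G))\cong\rd_{\sigma}\ \bigoplus_{r\in R_\sigma}\Omega^q(V_\sigma^r)^{Z_{\sigma,r}} .
\]
Here $\Omega^q$ denotes Schwartz forms, and the outer sum consists of rapidly decreasing families.}
\medskip

So every tempered current on the right side comes from the construction, which answers the question of \cite{ST}. Our main result is the geometric counterpart of Theorem II. Let $J$ be a Cartan subgroup with split part $\ka_J$, and let $P$ have Levi factor $L=Z_G(\ka_J)$. The \emph{higher orbital integral} of a cycle $c$ is the function
\[
F_c^J(x)=\cO^{L}_x(c_P)\in\Lambda^q(\ka_J\otimes\C).
\]
Let $\cF^q(G)$ be the space of families $(F^J)$ that are equivariant, rapidly decreasing, and satisfy Harish-Chandra's jump relations after projection to $\Lambda^q(\ka_J\otimes \C)$; see Definition \ref{def:F}.

\medskip
\noindent{\bf Theorem III.} {\em (Theorem \ref{thm:main}) For every $q\ge0$, the map $c\mapsto (F_c^J)_J$ is an isomorphism of Fr\'echet spaces
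\[
HH_q(\cS(G))\cong\cF^q(G).
\]
In particular, a Hochschild cycle is a boundary if and only if all its higher orbital integrals vanish.}
\medskip

The cocycles of \cite{ST} reappear when we pass to the periodic theory. Let $T_\circ A_\circ$ be the most compact Cartan subgroup, $n=\dim A_\circ$, and $\Phi_t=\Phi_{P_\circ,t}$ for regular $t\in T_\circ$. Let $[Q_\lambda]$ be the generators of $K$-theory constructed in \cite{ST}.

\medskip
\noindent{\bf Theorem IV.} {\em (Theorems \ref{thm:cyclic} and \ref{thm:periodic}, Corollary \ref{cor:pairing}) On $\cF^\bullet=\cF^\bullet(G)$, Connes' operator $B$ becomes $F\mapsto H\wedge F$, and
\[
HC_q(\cS(G))\cong \cF^q/(H\wedge\cF^{q-1})\ \oplus\ \bigoplus_{k\ge1}H^{q-2k}(\cF^\bullet).
\]
Suppose that $G$ is connected. Then $HP_{n+1}(\cS(G))=0$, and the cocycles $\Phi_t$ identify $HP_n(\cS(G))$ with an explicit space of functions on $T_\circ$. If moreover $n$ is even, then $\varphi\mapsto(\langle\varphi,[Q_\lambda]\rangle)_\lambda$ is a bijection from $HP^{\rm even}(\cS(G))$ onto the sequences of polynomial growth.}
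\medskip

These results have several predecessors. For $q=0$, the surjectivity in Theorem II is Arthur's trace Paley--Wiener theorem \cite{ArPW}, and the families of virtual characters are those of \cite{ArEll}. The $p$-adic analogue of Theorem II is due to Solleveld \cite{Sol}. Wassermann \cite{Wa88} studied the cyclic theory of $\cS(G)$ through algebras of invariant functions. Our matrix model is a smooth version of his description of $C^*_r(G)$ \cite{Wa87,CHST}. In Theorem II we therefore claim as new only the explicit form of the isomorphism and the control over all components at once. Higher orbital integrals for $p$-adic Hecke algebras go back to Blanc and Brylinski \cite{BB} and Nistor \cite{Ni}, and $c_P$ is analogous to Nistor's induction morphism. The induction over Cartan subgroups in Section \ref{sec:range} follows the pattern of \cite{Sh,Bo}. To our knowledge, Theorem III for $q>0$, the converse in Theorem I, and the geometric formula for $HC_q$ are new. We do not treat nonlinear covering groups or the algebra $C_c^\infty(G)$.

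Section \ref{sec:prelim} fixes notation and states the facts we use about orbital integrals and cyclic theory. Section \ref{sec:cocycles} constructs the cocycles. We prove Theorem II in Section \ref{sec:fourier} and Theorem III in Section \ref{sec:range}. Section \ref{sec:cyclic} completes the proof of Theorem I and proves Theorem IV. The appendix computes the homology of an algebra of invariant Schwartz functions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Levi subgroups and Cartan subgroups}

Fix a Cartan involution $\theta$ of $G$, with maximal compact subgroup $K$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\kp$. A \emph{Levi subgroup} is the centralizer $L$ of an abelian subspace of $\kp$. It is a group of the same kind as $G$. Write $L=M\times A_L$ for its Langlands decomposition, and $H_L\colon L\to\ka_L$ for the logarithm of the second component. Put $V_L=i\ka_L^*$. We regard $\Lambda^q_L$ as the space of constant $q$-forms on $V_L$. If $L'\subseteq L$, restriction of forms to $V_L\subseteq V_{L'}$ is a map $\pr_L\colon\Lambda^q_{L'}\to\Lambda^q_L$. It is induced by the orthogonal projection $\ka_{L'}\to\ka_L$.

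All Cartan subgroups are $\theta$-stable. Write $J=T\times\exp\ka_J$ with $T=J\cap K$, and put $L_J=Z_G(\ka_J)$. Then $\ka_{L_J}=\ka_J$, and the roots of $L_J$ are the imaginary roots of $J$. We write $H(x)=H_{L_J}(x)$ for $x\in J$. We call $J$ \emph{elliptic} in $L$ if $L=L_J$; the elliptic Cartan subgroups of $L$, if there are any, are conjugate. Choose positive imaginary roots, with half sum $\rho_J$, and set
\[
\Delta_J=\prod_{\beta>0}(1-\beta^{-1}),\qquad J'=\{x\in J:\Delta_J(x)\ne0\},\qquad \epsilon_J=|\Delta_J|/\Delta_J .
\]
Thus $|\Delta_J|=|D^{L_J}|^{1/2}$ on $J$.

We give $K$ mass one, and choose Haar measures on Levi and Cartan subgroups compatibly with $K$-conjugation. For a parabolic subgroup $P=LN$ with modular character $\delta_P$, we normalize $dn$ so that $dg=\delta_P(l)\,dk\,dl\,dn$ for $g=kln$.

\subsection{Harish-Chandra's Schwartz algebra and orbital integrals}

The space $\cS(G)$ consists of the smooth functions whose two-sided derivatives are $O(\Xi(g)(1+\|g\|)^{-N})$ for all $N$, where $\Xi$ is Harish-Chandra's spherical function and $\|g\|$ is the distance from $K$ to $gK$. It is a nuclear Fr\'echet algebra under convolution. A \emph{tempered virtual character} is a finite complex linear combination of irreducible tempered characters. We use the following facts, which apply to every Levi subgroup as well. For (H1)--(H3) see \cite{HC66,HC75}, and for the jump relations also \cite[\S4]{Sh} and \cite[\S3]{Bo}.

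\medskip\noindent{\bf (H1)} The map $f\mapsto\delta_P(l)^{1/2}\int_Nf(ln)\,dn$ is continuous from $\cS(G)$ to $\cS(L)$. Put $f_P(l)=\delta_P(l)^{1/2}\int_K\int_Nf(klnk^{-1})\,dn\,dk$. Then $\cO^G_x(f)=\cO^L_x(f_P)$ for $G$-regular $x\in L$, and $(\Ind_L^G\Theta)(f)=\Theta(f_P)$. If $L\ne G$, then $\Ind_L^G\Theta$ vanishes on the regular elliptic set.

\medskip\noindent{\bf (H2)} For a tempered virtual character $\Theta$ and $f\in\cS(G)$,
\[
\Theta(f)=\sum_J|W(G,J)|^{-1}\int_J|D^G(x)|^{1/2}\,\Theta(x)\,\cO^G_x(f)\,dx,
\]
the sum being over conjugacy classes of Cartan subgroups.

\medskip\noindent{\bf (H3)} The function $x\mapsto\cO_x^G(f)$ extends smoothly to $J'$. For every $N$ and every invariant differential operator $u$ on $J$, the seminorm $\sup_{J'}(1+\|H(x)\|)^N|u\,\cO^G_x(f)|$ is continuous on $\cS(G)$.

Let $\beta$ be an imaginary root. Call $x\in J$ \emph{$\beta$-semiregular} if $\pm\beta$ are the only roots equal to $1$ at $x$. Let $X_\beta$ be the multiple of the coroot with $\beta(X_\beta)=2i$. For a function $F$ on $J'$ and $k\ge0$, put
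\[
[F]_{x,\beta,k}=\Big(\lim_{t\downarrow0}-\lim_{t\uparrow0}\Big)\partial_t^k\big(\sgn(t)F(x\exp tX_\beta)\big).
\]
If $\beta$ is compact, then $[\cO^G(f)]_{x,\beta,k}=0$. If $\beta$ is noncompact, choose $Y_\beta\in\kp$ in the copy of $\mathfrak{sl}(2,\R)$ attached to $\beta$, with eigenvalues $0,\pm2$ on that copy. Let $J_\beta$ be the Cartan subgroup with Lie algebra $\ker\beta\oplus\R Y_\beta$. Then $x\in J_\beta'$, $\dim\ka_{J_\beta}=\dim\ka_J+1$, and
\[
[\cO^G(f)]_{x,\beta,k}=\kappa(x,\beta)\,i^k\,\partial_t^k\,\cO^G_{x\exp tY_\beta}(f)\big|_{t=0}.
\]
The constant $\kappa(x,\beta)$ is independent of $f$ and $k$. By (H1), the constant for $L_J$ also serves for $G$.

\medskip\noindent{\bf (H4)} Let $J$ be elliptic in $L$. For a unitary character $\chi$ of $J$, put $\theta_\chi=\sum_{w\in W(L,J)}w(\chi/\Delta_J)$. Each $\theta_\chi$ is the restriction to $J'$ of a tempered virtual character of $L$. The restriction to $J'$ of an irreducible tempered character of $L$ is either $0$ or some $\pm\theta_\chi$, where $d\chi+\rho_J$ represents the infinitesimal character. This is the character formula for discrete series and their limits, combined with the classification of tempered representations \cite{KZ}, \cite[Chapters XII and XIV]{Kn}.

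\subsection{Cyclic theory}

For a Fr\'echet algebra $\cA$ and a Fr\'echet bimodule $\cM$, let $C_q(\cA,\cM)=\cM\hot\cA^{\hot q}$, with the Hochschild boundary $b$. Write $C_\bullet(\cA)=C_\bullet(\cA,\cA)$. Its homology $HH_\bullet(\cA)$ is taken without closing the image of $b$. Cochains are continuous, as in \cite{ST}. We refer to \cite{Co,Lo} for cyclic theory.

Two facts from functional analysis will be used. The completed tensor product with a nuclear Fr\'echet space preserves exact sequences of Fr\'echet spaces. If a complex of Fr\'echet spaces has differentials with closed range, then the cohomology of its dual is the dual of its homology.

A \emph{splitting} of $\cA$ is a continuous linear right inverse $s\colon\cA\to\cA\hot\cA$ of the multiplication such that $s(aa')=s(a)a'$. Then $s\otimes\mathrm{id}$ contracts the bar complex, so $\cA$ is $H$-unital. In that case Connes' exact sequence holds. Moreover, $C_\bullet(\cA)$ includes quasi-isomorphically into the reduced complex of the unitalization $\cA^+$, on which $B$ is defined. The next lemma is due to Wodzicki \cite{Wo}.

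\begin{lemma}\label{lem:wod}
Let $\cA$ be an ideal in an algebra $\widetilde\cA=\cA\oplus\cA_0$. Here $\cA_0$ is a Fr\'echet space, or a space of countable dimension with which tensor products are taken algebraically. Let $\cM$ be an $\widetilde\cA$-bimodule whose right bar complex $(\cM\hot\cA^{\hot k},b')_{k\ge0}$ has a continuous contraction. Then $C_\bullet(\cA,\cM)\to C_\bullet(\widetilde\cA,\cM)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $F_p$ be the subcomplex in which only the last $p$ factors may lie outside $\cA$. Then $F_0=C_\bullet(\cA,\cM)$, and the filtration is finite in each degree. The quotient $F_{p+1}/F_p$ is the right bar complex tensored with $\cA_0\hot\widetilde\cA^{\hot p}$, because every other face lands in $F_p$. So it is acyclic.
\end{proof}

\section{Higher orbital integrals}\label{sec:cocycles}

\subsection{Higher constant terms}

Fix $P=LN$. Let $\cD^\bullet=C^\infty(K\times K,\cS(L))\otimes\Lambda^\bullet_L$, with the product
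\[
(\phi*\psi)(k,k'')=\int_K\phi(k,k')*\psi(k',k'')\,dk' .
\]
The integrand uses convolution on $L$ and the exterior product. Since $H_L$ is a homomorphism, $d\phi=H_L\wedge\phi$ is a graded derivation of $\cD^\bullet$, and $d^2=0$. For $f\in\cS(G)$, define
\[
f^P(k,k')(l)=\delta_P(l)^{1/2}\int_Nf(klnk'^{-1})\,dn .
\]
For a tempered representation $\tau$ of $L$ of finite length and $\nu\in V_L$, let $\tau_\nu=\tau\otimes e^{\nu(H_L)}$. We realize $\pi_{\tau,\nu}=\Ind_P^G\tau_\nu$ on the $(K\cap L)$-equivariant square-integrable functions on $K$. This space does not depend on $\nu$.

\begin{lemma}\label{lem:kernel}
The map $f\mapsto f^P$ is a continuous algebra homomorphism $\cS(G)\to\cD^0$. The operator on $K$ with kernel $\tau_\nu(f^P(k,k'))$ equals $\pi_{\tau,\nu}(f)$ on equivariant functions, and is zero on their orthogonal complement.
\end{lemma}

\begin{proof}
Continuity follows from (H1), since $K\times K$ acts smoothly on $\cS(G)$. For fixed $k$, the substitution $g=kl_1n_1k'^{-1}$ gives $dg=dl_1\,dn_1\,dk'$. Hence
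\[
(f*f')(klnk''^{-1})=\int f(kl_1n_1k'^{-1})\,f'(k'n_1^{-1}l_1^{-1}lnk''^{-1})\,dl_1\,dn_1\,dk' .
\]
Integrate over $n$, which absorbs $n_1^{-1}$, and multiply by $\delta_P(l)^{1/2}=\delta_P(l_1)^{1/2}\delta_P(l_1^{-1}l)^{1/2}$. This proves multiplicativity.

For a vector $v$ of the induced representation, the same substitution gives $v(g^{-1}k)=\delta_P(l_1)^{1/2}\tau_\nu(l_1)v(k')$. This yields the kernel. The last assertion follows from the identity $f^P(km,k'm')(l)=f^P(k,k')(mlm'^{-1})$ for $m,m'\in K\cap L$.
\end{proof}

\begin{definition}\label{def:cP}
For $c=f_0\otimes\dots\otimes f_q$, put
\[
c_P=\frac1{q!}\int_K\big(f_0^P*df_1^P*\dots*df_q^P\big)(k,k)\,dk\ \in\ \cS(L)\otimes\Lambda_L^q ,
\]
and extend continuously to $C_q(\cS(G))$. For a continuous conjugation-invariant functional $D$ on $\cS(L)\otimes\Lambda^q_L$, put $\Phi_{P,D}(c)=D(c_P)$. We call $D$ \emph{closed} if it vanishes on $H_L\wedge(\cS(L)\otimes\Lambda_L^{q-1})$.
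\end{definition}

\subsection{Cocycle and cyclic conditions}

\begin{theorem}\label{thm:cocycle}
$\Phi_{P,D}$ is a continuous Hochschild cocycle. It is cyclic if $D$ is closed.
\end{theorem}

\begin{proof}
A continuous invariant functional on $\cS(L)$ is a trace. Therefore $\phi\mapsto D(\int_K\phi(k,k)\,dk)$ is a graded trace of degree $q$ on $\cD^\bullet$. For any graded trace $\int$, the Leibniz rule shows that the coboundary of $\int a_0\,da_1\cdots da_q$ is the trace of a commutator, hence zero. If $D$ is closed, the graded trace is closed, and the cochain is cyclic \cite[Part II, \S1]{Co}. Now pull back along $f\mapsto f^P$.
\end{proof}

\begin{example}\label{ex:ST}
Take for $D$ the orbital integral at a semisimple $x\in L$, paired with $\xi\in(\Lambda^q_L)^*$. It is closed when the contraction of $\xi$ with $H_L(x)$ vanishes, and so for all $\xi$ if $x\in M$.

Suppose that $x\in M$, $q=\dim\ka_L$ and $\xi=\det$. Then $q!\,\Phi_{P,D}$ is the cocycle $\Phi_{P,x}$ of \cite{ST}. To see this, substitute $g_j=k_jl_jn_jk_{j+1}^{-1}$, with $k_{q+1}=k$, in their formula. Their determinant has columns $H_L(l_j)+\dots+H_L(l_q)$, so it equals $\det(H_L(l_1),\dots,H_L(l_q))$. The modular factors cancel because $\delta_P(x)=1$. This rewriting appears in \cite[\S3]{HST}.
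\end{example}

\section{The Fourier transform of higher orbital integrals}\label{sec:fourier}

\subsection{Parabolic induction}

We write $\|\tau\|$ for the norm of the infinitesimal character of $\tau$, and $\|\mu\|$ for the norm of a highest weight of $\mu\in\widehat K$. A family of $K$-equivariant operators depending on $(\tau,\nu)$ is \emph{tame} if each $\nu$-derivative, restricted to the $\mu$-isotypic space, is bounded by a polynomial in $\|\tau\|+\|\nu\|+\|\mu\|$.

\medskip\noindent{\bf (A1)} Let $P,P'$ have Levi factor $L$, and let $\tau$ be an irreducible tempered representation of $L$. There are unitary normalized intertwining operators $\cR_{P'|P}(\tau,\nu)$ from $\Ind_P^G\tau_\nu$ to $\Ind_{P'}^G\tau_\nu$, smooth in $\nu\in V_L$. They are transitive in $(P',P)$, and compatible with $K$-conjugation and with induction in stages \cite[Theorem 2.1]{ArInt}. They form a tame family \cite[\S2]{ArFT}.

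\medskip
Let $\sigma$ be a discrete series representation of $M$, where $L_\sigma=M A$ is a Levi subgroup. Extend $\sigma$ trivially to $A$, choose a parabolic subgroup with Levi factor $L_\sigma$, and put $V_\sigma=V_{L_\sigma}$. Let $E_\sigma$ be the space of $\pi_{\sigma,\nu}$, and let $W_\sigma$ be the stabilizer of $\sigma$ in $N_K(A)/Z_K(A)$. The operators of (A1), composed with translation by a representative of $w\in W_\sigma$, give tame unitary intertwiners $U_\sigma(w,\nu)$ from $\pi_{\sigma,\nu}$ to $\pi_{\sigma,w\nu}$. They satisfy
\begin{equation}\label{eq:cocycle}
U_\sigma(w_1w_2,\nu)=U_\sigma(w_1,w_2\nu)\,U_\sigma(w_2,\nu)
\end{equation}
up to scalars that do not depend on $\nu$.

\medskip\noindent{\bf (A2)} Let $\Sigma'_\sigma$ be the set of roots of $A$ whose rank-one Plancherel factor vanishes at $\sigma$. Its reflections generate a normal subgroup $W'_\sigma$ of $W_\sigma$. We have $W_\sigma=W'_\sigma\rtimes R_\sigma$, where $R_\sigma$ is the stabilizer of a chamber of $W'_\sigma$. The group $R_\sigma$ is a product of groups of order two. The operators $U_\sigma(w,0)$ with $w\in W'_\sigma$ are scalars, and those with $w\in R_\sigma$ form a basis of the commutant of $\pi_{\sigma,0}$. See \cite[\S13]{KS}, \cite{KnC} and \cite[\S2]{ArEll}.

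\medskip\noindent{\bf (A3)} The lowest $K$-types $\mu$ of $E_\sigma$ have multiplicity one and satisfy $\|\mu\|\le C(1+\|\sigma\|)$. Every irreducible summand of $\pi_{\sigma,0}$ contains one of them \cite[Chapter 6]{Vo}.

\medskip
We rescale $U_\sigma(w,\nu)$ by a constant so that $U_\sigma(w,0)$ is the identity on a fixed lowest $K$-type. Then \eqref{eq:cocycle} holds exactly, and $U_\sigma(w,0)=1$ for $w\in W'_\sigma$. By (A2), every character of $R_\sigma$ occurs in $E_\sigma$, and the eigenspaces are the irreducible summands of $\pi_{\sigma,0}$. These summands are pairwise inequivalent.

Let $\cP(G)$ be a set of representatives of the pairs $(L_\sigma,\sigma)$ modulo $K$-conjugacy, chosen so that finitely many Levi subgroups occur. Then the triples $(V_\sigma,W'_\sigma,R_\sigma)$ range over a finite set.

\medskip\noindent{\bf (A4)} The map $f\mapsto(\pi_{\sigma,\nu}(f))_{\sigma\in\cP(G)}$ is a topological isomorphism from $\cS(G)$ onto the algebra of smooth families $a_\sigma(\nu)$ with two properties. First,
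\[
a_\sigma(w\nu)=U_\sigma(w,\nu)\,a_\sigma(\nu)\,U_\sigma(w,\nu)^{-1}\qquad(w\in W_\sigma).
\]
Second, the block between the $K$-types $\mu,\mu'$ of each derivative of $a_\sigma(\nu)$ decreases rapidly in $\|\sigma\|+\|\nu\|+\|\mu\|+\|\mu'\|$. This is Arthur's theorem \cite{Ar75}; see also \cite{ArPW}.

\subsection{Derivatives of the Fourier transform}

Let $E$ be a unitary $K$-module whose multiplicities grow polynomially. An operator on $E$ is \emph{smoothing} if its blocks between $K$-types decrease rapidly. By a \emph{family} we mean a continuous homomorphism $\pi$ from $\cS(G)$ to the smooth functions on a vector space with values in the smoothing operators. It defines differential forms
\[
\omega_\pi(f_0\otimes\dots\otimes f_q)=\frac1{q!}\Tr\big(\pi(f_0)\,d\pi(f_1)\wedge\dots\wedge d\pi(f_q)\big).
\]

\begin{proposition}\label{prop:fourier}
Let $\Theta$ be the character of $\tau$, and $\Theta_\nu$ that of $\tau_\nu$. For the family $\pi=(\pi_{\tau,\nu})_{\nu\in V_L}$ and every chain $c$, we have $\omega_\pi(c)(\nu)=\Theta_\nu(c_P)$.
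\end{proposition}

\begin{proof}
The differential of $\nu\mapsto\tau_\nu(\phi)$ is $\tau_\nu(H_L\phi)$. So $d\pi(f)$ has kernel $\tau_\nu(df^P)$, by Lemma \ref{lem:kernel}. The trace of the product is the integral of the trace of its kernel over the diagonal.
\end{proof}

\begin{lemma}\label{lem:gauge}
Suppose that $\pi'=\Gamma^{-1}\pi\Gamma$, where $\Gamma(\nu)$ is a tame family of unitary operators. Then $\omega_{\pi'}(c)=\omega_\pi(c)$ for every Hochschild cycle $c$.
\end{lemma}

\begin{proof}
We have $\Gamma\,d\pi'(f)\,\Gamma^{-1}=d\pi(f)+[\pi(f),d\Gamma\,\Gamma^{-1}]$. Fix $\nu$ and $q$ tangent vectors. Then $\omega_{\pi'}-\omega_\pi$ is a linear combination of cochains
\[
\Tr\big(\pi(f_0)\delta_1(f_1)\cdots\delta_q(f_q)\big).
\]
Each $\delta_i$ is a derivation along $\pi$, and some $\delta_j$ equals $[\pi(\cdot),X]$ with $X$ of polynomial growth on $K$-types. By the Leibniz rule, this cochain is up to sign the coboundary of
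\[
\Tr\big(\pi(f_0)\delta_1(f_1)\cdots\delta_{j-1}(f_{j-1})\,X\,\delta_{j+1}(f_j)\cdots\delta_q(f_{q-1})\big).
\]
The latter is continuous, since $X$ multiplies smoothing operators continuously.
\end{proof}

\begin{corollary}\label{cor:levi}
Let $c$ be a cycle and $\Theta$ a tempered virtual character of $L$. Then $\Theta(c_P)$ does not depend on the choice of $P$; we denote it by $\Theta(c_L)$. For $k\in K$, and for a tempered virtual character $\Theta'$ of a Levi subgroup $L'\subseteq L$,
\[
(k\cdot\Theta)(c_{kLk^{-1}})=\Ad(k)\,\Theta(c_L),\qquad(\Ind_{L'}^L\Theta')(c_L)=\pr_L\Theta'(c_{L'}).
\]
\end{corollary}

\begin{proof}
For the independence, apply Lemma \ref{lem:gauge} to $\cR_{P'|P}$ and use Proposition \ref{prop:fourier}. The first identity is a change of variables in Definition \ref{def:cP}. For the second, choose $P'\subseteq P$ with Levi factor $L'$. By induction in stages, the family induced from $L$ is the restriction to $V_L$ of the family induced from $L'$. Apply Proposition \ref{prop:fourier} to both.
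\end{proof}

\subsection{A matrix model}

The next lemma makes the action of $W_\sigma$ independent of $\nu$. Its continuous version is in \cite{Wa87} and \cite[\S2]{CHST}. We need estimates that are uniform in $\sigma$.

\begin{lemma}\label{lem:straight}
There is a tame family of unitary operators $\Gamma_\sigma(\nu)$ on $E_\sigma$ such that
\[
U_\sigma(w,\nu)\,\Gamma_\sigma(\nu)=\Gamma_\sigma(w\nu)\,U_\sigma(w,0).
\]
\end{lemma}

\begin{proof}
We work on one $K$-isotypic space, which is finite-dimensional, and write $U_w=U_\sigma(w,\cdot)$. The one-form $\alpha=|W_\sigma|^{-1}\sum_wU_w^{-1}dU_w$ is skew-Hermitian and tame. Differentiating \eqref{eq:cocycle} and averaging over $w_1$ gives
\[
\alpha=U_w^{-1}(w^*\alpha)U_w+U_w^{-1}dU_w .
\]
Put $A(t,\nu)=\alpha_{t\nu}(\nu)$. Solve $\partial_tY=-AY$ with $Y(0,\nu)=1$, and let $\Gamma_\sigma(\nu)=Y(1,\nu)$. The solution is unitary and commutes with $K$. By the displayed identity, $U_w(t\nu)Y(t,\nu)$ and $Y(t,w\nu)U_w(0)$ solve the same equation with the same initial value. This gives the stated relation.

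For a multi-index $\gamma\neq0$ in $\nu$, we have
\[
\partial_t\partial^\gamma Y=-A\,\partial^\gamma Y-\sum_{0<\gamma'\le\gamma}\binom{\gamma}{\gamma'}\partial^{\gamma'}\!A\ \partial^{\gamma-\gamma'}Y,\qquad\partial^\gamma Y(0,\nu)=0 .
\]
The homogeneous equation has a unitary propagator. By Duhamel's formula, $\|\partial^\gamma Y\|$ is at most the supremum over $t\in[0,1]$ of the norm of the sum. Tameness follows by induction on $|\gamma|$.
\end{proof}

Choose an orthonormal basis $(e_j)_{j\in I_\sigma}$ of $E_\sigma$ such that $e_j$ lies in a $K$-isotypic space, of type $\mu_j$, and transforms under $U_\sigma(\cdot,0)$ by a character $\chi_j$ of $R_\sigma$. Put $|j|=1+\|\sigma\|+\|\mu_j\|$. The $\mu$-isotypic space of $E_\sigma$ has dimension $O((\dim\mu)^2)$, and the number of $\sigma$ with $\|\sigma\|\le t$ grows polynomially in $t$. So $\sum_\sigma\sum_j|j|^{-N}<\infty$ for large $N$.

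Let $\cB_\sigma=\cS(V_\sigma)^{W'_\sigma}$, with pointwise multiplication, and let $\cB_\sigma^\chi$ be its eigenspaces under $R_\sigma$. Put
\[
\tilde f_\sigma(\nu)=\Gamma_\sigma(\nu)^{-1}\pi_{\sigma,\nu}(f)\,\Gamma_\sigma(\nu).
\]
By (A4) and Lemma \ref{lem:straight}, the map $f\mapsto\tilde f$ identifies $\cS(G)$ with the algebra $\cA$ of block diagonal matrices
\begin{equation}\label{eq:model}
(a_{ij}),\qquad a_{ij}\in\cB_\sigma^{\chi_i\chi_j}\quad(i,j\in I_\sigma,\ \sigma\in\cP(G)),
\end{equation}
whose Schwartz seminorms decrease rapidly in $|i|+|j|$.

\subsection{Differential forms on the tempered dual}

Let $X_\sigma$ be Fr\'echet spaces taken from a finite list. We write $\bigoplus^{\rm rd}_\sigma X_\sigma$ for the space of families whose seminorms decrease rapidly in $\|\sigma\|$. This is a finite sum of tensor products with nuclear sequence spaces. So the construction preserves exactness, and hence also quasi-isomorphisms. Define
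\[
\Omega^q(\widehat G)=\rd_{\sigma\in\cP(G)}\ \bigoplus_{r\in R_\sigma}\Omega^q(V_\sigma^r)^{Z_{\sigma,r}},
\]
with $Z_{\sigma,r}=Z_{W'_\sigma}(r)\rtimes R_\sigma$ the centralizer of $r$ in $W_\sigma$. For $c=f_0\otimes\dots\otimes f_q$, put
\begin{equation}\label{eq:hat}
\widehat c_{\sigma,r}=\frac1{q!}\Tr\big(U_\sigma(r,0)\,\tilde f_{0,\sigma}\,d\tilde f_{1,\sigma}\wedge\dots\wedge d\tilde f_{q,\sigma}\big)\Big|_{V^r_\sigma}.
\end{equation}

\begin{theorem}\label{thm:spectral}
The algebra $\cS(G)$ has a splitting. The map $c\mapsto\widehat c$ is a continuous quasi-isomorphism from $C_\bullet(\cS(G))$ to $\Omega^\bullet(\widehat G)$ with zero differential. Consequently $b$ has closed range, and $HH_q(\cS(G))\cong\Omega^q(\widehat G)$ as Fr\'echet spaces.
\end{theorem}

The proof is in Section \ref{subsec:proof}. We first express $\widehat c$ through higher constant terms.

Let $\sigma$ be any discrete series representation of a Levi subgroup, with split component $\ka$, and let $w\in W_\sigma$. Put $L_w=Z_G(\ka^w)$. A representative of $w$ lies in $L_w$, so $\ka_{L_w}=\ka^w$ and $V_{L_w}=V_\sigma^w$. Using the induced representation and the intertwiner of the group $L_w$, define a tempered virtual character of $L_w$ by
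\[
\Theta_{\sigma,w}(\phi)=\Tr\big(U_\sigma^{L_w}(w,0)\,\pi^{L_w}_{\sigma,0}(\phi)\big).
\]
Up to a nonzero scalar it depends only on $(L_\sigma,\sigma,w)$, and it is natural under $K$-conjugation. We write $\Theta_{\sigma,w,\nu}$ for its twist by $\nu\in V^w_\sigma$.

\begin{lemma}\label{lem:compare}
Let $\sigma\in\cP(G)$ and $r\in R_\sigma$. The scalar can be chosen so that $\Theta_{\sigma,r}$ is a sum, with signs, of at most $|W_\sigma|$ irreducible characters, and so that every cycle $c$ satisfies
\[
\widehat c_{\sigma,r}(\nu)=\Theta_{\sigma,r,\nu}(c_{L_r}),\qquad\nu\in V_\sigma^r .
\]
\end{lemma}

\begin{proof}
Let $P$ be the parabolic subgroup used to define $\pi_{\sigma,\nu}$. Choose $Q$ with Levi factor $L_r$, and $P'\subseteq Q$ with Levi factor $L_\sigma$. Let $\nu\in V^r_\sigma$. The tame unitary operator $\cR_{P'|P}(\sigma,\nu)\Gamma_\sigma(\nu)$ carries $\tilde f_\sigma(\nu)$ to the action of $f$ in $\Ind_Q^G(\pi^{L_r}_{\sigma,0})_\nu$.

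By Lemma \ref{lem:straight} and (A1), the same operator carries the involution $U_\sigma(r,0)$ to a constant multiple of the operator induced from $U^{L_r}_\sigma(r,0)$. Rescale the latter so that the constant is $1$. Its eigenspaces give a decomposition $\pi_{\sigma,0}^{L_r}=\tau^+\oplus\tau^-$, and $\Theta_{\sigma,r}$ is the difference of the two characters. By (A2), there are at most $|W_\sigma|$ irreducible summands in total. Now apply Lemma \ref{lem:gauge} and Proposition \ref{prop:fourier} to each of the two eigenspaces.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}}\label{subsec:proof}

We work with the algebra $\cA$ of \eqref{eq:model}, and write $e_{ij}$ for its matrix units.

\medskip\noindent{\bf Step 1:} \emph{Splittings.} Let $\zeta\ge0$ be a smooth radial function on $V_\sigma$ with compact support and $\zeta(0)=1$. Put
\[
\vartheta(x,y)=\sum_{w\in W_\sigma}\zeta(x-wy)\Big/\sum_{w\in W_\sigma}\zeta(y-wy).
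\]
This function is $W_\sigma$-invariant in each variable, has bounded derivatives, and equals $1$ on the diagonal. On its support, $\|x\|-\|y\|$ is bounded. Hence $s(\phi)(x,y)=\vartheta(x,y)\phi(y)$ is a splitting of $\cB_\sigma$, and it maps $\cB_\sigma^\chi$ into $\cB_\sigma^1\hot\cB_\sigma^\chi$. Likewise,
\[
a\longmapsto\sum_{j,k}s(a_{jk})\,e_{jj}\otimes e_{jk}
\]
is a splitting of $\cA$. The sum converges because the entries decrease rapidly.

\medskip\noindent{\bf Step 2:} \emph{Reduction to scalar functions.} Define $\widetilde\cA$ as in \eqref{eq:model}, with $\cB_\sigma$ replaced by its unitalization $\cB^+_\sigma$. Let $\cB_{\sigma,r}$ be $\cB_\sigma$ with the bimodule structure $\phi\cdot m\cdot\phi'=r(\phi)m\phi'$. For $a=a_0\otimes\dots\otimes a_q\in C_q(\widetilde\cA,\cA)$ and a character $\chi$ of $R_\sigma$, put
\[
\tr_{\sigma,\chi}(a)=\sum_{\substack{j_0,\dots,j_q\in I_\sigma\\ \chi_{j_0}=\chi}}(a_0)_{j_0j_1}\otimes\dots\otimes(a_q)_{j_qj_0},\qquad\tr_{\sigma,r}=\sum_\chi\chi(r)\tr_{\sigma,\chi}.
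\]
We have $\chi_{j_q}(r)(a_q)_{j_qj_0}=\chi_{j_0}(r)\,r\big((a_q)_{j_qj_0}\big)$. So we obtain a continuous chain map
\begin{equation}\label{eq:tr}
\tr\colon C_\bullet(\widetilde\cA,\cA)\longrightarrow\rd_\sigma\ \bigoplus_{r\in R_\sigma}C_\bullet(\cB_\sigma^+,\cB_{\sigma,r})^{R_\sigma}.
\end{equation}
We show that it is a homotopy equivalence by the usual Morita argument \cite[\S1.2]{Lo}.

By (A3), for each $\sigma$ and $\chi$ we can choose an index $[\chi]\in I_\sigma$ with character $\chi$ and with $|[\chi]|\le C(1+\|\sigma\|)$. Describe the target of \eqref{eq:tr} by the components $\tr_{\sigma,\chi}$. Let $\phi_k$ have character $\psi_k$, with $\psi_0\cdots\psi_q=1$. Define $\iota$ on $\phi_0\otimes\dots\otimes\phi_q$, placed in the component $(\sigma,\chi)$, to be
\[
\phi_0e_{[\chi][\chi\psi_0]}\otimes\phi_1e_{[\chi\psi_0][\chi\psi_0\psi_1]}\otimes\dots\otimes\phi_qe_{[\chi\psi_0\cdots\psi_{q-1}][\chi]} .
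\]
The bound on $|[\chi]|$ makes $\iota$ continuous, and $\tr\circ\,\iota=\mathrm{id}$.

The elements $u_j=e_{j[\chi_j]}$ and $v_j=e_{[\chi_j]j}$ lie in $\widetilde\cA$, and $\sum_jau_jv_j=a$ for $a\in\widetilde\cA$. We have
\[
\iota\tr(a)=\sum v_{j_0}a_0u_{j_1}\otimes\dots\otimes v_{j_q}a_qu_{j_0}.
\]
This is a chain map, and $\tr$ is onto, so $\iota$ is a chain map too. For $0\le m\le q$, put
\[
h_m(a)=\sum a_0u_{j_1}\otimes v_{j_1}a_1u_{j_2}\otimes\dots\otimes v_{j_m}a_mu_{j_{m+1}}\otimes v_{j_{m+1}}\otimes a_{m+1}\otimes\dots\otimes a_q .
\]
Each summation index is a column index of some $a_k$, and the seminorms of $u_j$ and $v_j$ grow polynomially in $|j|$. So the sums converge absolutely and define continuous maps. The face maps $d_i$ satisfy
\[
d_ih_m=h_{m-1}d_i\ \ (i<m),\qquad d_mh_m=d_mh_{m-1}\ \ (m>0),\qquad d_ih_m=h_md_{i-1}\ \ (i>m+1),
\]
together with $d_0h_0=\mathrm{id}$ and $d_{q+1}h_q=\iota\tr$. Thus $\sum(-1)^mh_m$ is a homotopy between $\mathrm{id}$ and $\iota\tr$.

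By Step 1 and Lemma \ref{lem:wod}, replacing $\widetilde\cA$ by $\cA$ and $\cB_\sigma^+$ by $\cB_\sigma$ does not change the homology of either side of \eqref{eq:tr}. So $\tr$ restricts to a quasi-isomorphism
\[
C_\bullet(\cA)\longrightarrow\rd_\sigma\ \bigoplus_{r\in R_\sigma}C_\bullet(\cB_\sigma,\cB_{\sigma,r})^{R_\sigma}.
\]

\medskip\noindent{\bf Step 3:} \emph{Passage to forms.} Each $r\in R_\sigma$ preserves a chamber, so it fixes a $W'_\sigma$-regular vector. Proposition \ref{prop:HKR} gives an $R_\sigma$-equivariant quasi-isomorphism
\[
C_\bullet(\cB_\sigma,\cB_{\sigma,r})\to\Omega^\bullet(V_\sigma^r)^{Z_{W'_\sigma}(r)}.
\]
Take $R_\sigma$-invariants and the rapidly decreasing sum. The composite with $\tr$ is \eqref{eq:hat}, which is therefore a quasi-isomorphism. The boundaries form the kernel of a continuous map on the cycles, so they are closed. The last assertion follows from the open mapping theorem. \qed

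\begin{corollary}\label{cor:density}
For $\phi\in\cS(L)$, all tempered characters vanish on $\phi$ if and only if all regular orbital integrals vanish on $\phi$.
\end{corollary}

\begin{proof}
This is classical. One direction is (H2). Conversely, if the characters vanish, then $\phi$ is a boundary by Theorem \ref{thm:spectral} for $L$ with $q=0$. So every continuous trace vanishes on $\phi$.
\end{proof}

\section{The range of higher orbital integrals}\label{sec:range}

\subsection{The main result}

Let $c$ be a Hochschild $q$-cycle and $J$ a Cartan subgroup. Choose $P$ with Levi factor $L_J$, and put
\[
F_c^J(x)=\cO_x^{L_J}(c_P)\in\Lambda^q_{L_J},\qquad x\in J'.
\]
By Corollaries \ref{cor:levi} and \ref{cor:density}, this does not depend on $P$. By Theorem \ref{thm:cocycle}, it vanishes when $c$ is a boundary.

\begin{definition}\label{def:F}
Let $\cF^q(G)$ be the space of families of smooth functions $F^J\colon J'\to\Lambda^q_{L_J}$, indexed by the Cartan subgroups, with the following properties.
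\begin{enumerate}
\item $F^{kJk^{-1}}(kxk^{-1})=\Ad(k)F^J(x)$ for $k\in K$.
\item The quantity $\sup_{J'}(1+\|H(x)\|)^N\|uF^J(x)\|$ is finite for every $N$ and every invariant differential operator $u$ on $J$.
\item For every imaginary root $\beta$, every $\beta$-semiregular $x\in J$ and every $k\ge0$,
\[
[F^J]_{x,\beta,k}=\begin{cases}0&\beta\text{ compact},\\ \kappa(x,\beta)\,i^k\,\partial_t^k\,\pr_{L_J}F^{J_\beta}(x\exp tY_\beta)\big|_{t=0}&\beta\text{ noncompact}.\end{cases}
\]
\end{enumerate}
The seminorms in (2) make $\cF^q(G)$ a Fr\'echet space.
\end{definition}

\begin{theorem}\label{thm:main}
The map $c\mapsto F_c$ is an isomorphism of Fr\'echet spaces $HH_q(\cS(G))\to\cF^q(G)$. The cocycles $c\mapsto\xi(\cO^{L_J}_x(c_P))$, with $x\in J$ regular and $\xi\in(\Lambda^q_{L_J})^*$, span a weakly dense subspace of $HH^q(\cS(G))$.
\end{theorem}

\begin{remark}
An equivariant smooth function with compact support in the regular set of one Cartan subgroup defines an element of $\cF^q(G)$. So no Cartan subgroup with $\dim\ka_J\ge q$ can be omitted from the theorem. It also follows that $HH_q(\cS(G))\ne0$ exactly when $q$ is at most the real rank of $G$. For $G=SL(2,\R)$, the space $HH_1$ consists of the Schwartz functions on $\{\pm1\}\times\R$ that are odd in the second variable.
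\end{remark}

\subsection{Descent and injectivity}

\begin{lemma}\label{lem:descent}
Let $c$ be a cycle, $P=LN$ a parabolic subgroup, and $J\subseteq L$ a Cartan subgroup. For every $L$-regular $x\in J$, we have $\cO^L_x(c_P)=\pr_LF^J_c(x)$.
\end{lemma}

\begin{proof}
Choose $P'\subseteq P$ with Levi factor $L_J$. Let $\phi\in\cS(L_J)\otimes\Lambda^q_L$ be the ordinary constant term of $c_P$ along $P'\cap L$. By (H1) and Corollary \ref{cor:levi}, every tempered character takes the same value on $\phi$ and on $\pr_Lc_{P'}$. By Corollary \ref{cor:density}, their orbital integrals agree. Finally, $\cO^L_x(c_P)=\cO^{L_J}_x(\phi)$ by (H1).
\end{proof}

We can now check that $F_c\in\cF^q(G)$. Property (1) follows from Corollaries \ref{cor:levi} and \ref{cor:density}. Property (2), and the continuity of $c\mapsto F_c$, follow from (H3) for $L_J$. For (3), apply the jump relations of $L_J$ to $c_P$, and use Lemma \ref{lem:descent} on $J_\beta\subseteq L_J$.

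Suppose that $F_c=0$. By Lemma \ref{lem:descent}, all regular orbital integrals of every $c_P$ vanish, and hence so do all characters. By Lemma \ref{lem:compare}, $\widehat c=0$. So $c$ is a boundary by Theorem \ref{thm:spectral}. This proves injectivity.

\subsection{Surjectivity}

Call $w\in W_\sigma$ \emph{good} if no root in $\Sigma'_\sigma$ vanishes on $\ka_{L_w}$. This means that $w$ fixes a point of an open chamber. Equivalently, $w$ is $W'_\sigma$-conjugate to an element of $R_\sigma$. So every good triple $(L_\sigma,\sigma,w)$ is $K$-conjugate to one with $\sigma\in\cP(G)$ and $w\in R_\sigma$.

The roots that vanish on $\ka_{L_w}$ are the roots of $L_w$, and the rank-one Plancherel factor of such a root is the same in $L_w$ as in $G$. Hence goodness does not depend on the ambient Levi subgroup containing $L_w$.

\begin{lemma}\label{lem:span}
The tempered virtual characters of a Levi subgroup $L$ are spanned by the characters $\Ind_{L_w}^L\Theta_{\sigma,w,\nu}$ with $L_w\subseteq L$, $w$ good and $\nu\in V_\sigma^w$.
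\end{lemma}

\begin{proof}
By the preceding observation we may take $L=G$. An irreducible tempered representation is a summand of some $\pi_{\sigma,\nu}$. We may assume that $\nu$ lies in the closed chamber preserved by $R_\sigma$. If $w'\in W'_\sigma$, $r\in R_\sigma$ and $w'r\nu=\nu$, then $r\nu$ and $\nu$ are $W'_\sigma$-conjugate points of that closed chamber, so $r\nu=\nu$. Thus the stabilizer of $\nu$ in $W_\sigma$ acts on $E_\sigma$, through $U_\sigma(\cdot,0)$, via the stabilizer $R_\nu$ of $\nu$ in $R_\sigma$.

In the model \eqref{eq:model}, the values at $\nu$ are all the smoothing operators that commute with $R_\nu$. Indeed, multiply such an operator by a bump function at $\nu$ and sum over $W_\sigma$. So the irreducible summands are the eigenspaces of $R_\nu$. Their characters are linear combinations of the functionals $f\mapsto\Tr(U_\sigma(r,0)\tilde f_\sigma(\nu))$ with $r\in R_\nu$. By Lemma \ref{lem:compare} with $q=0$, these are the characters $\Ind_{L_r}^G\Theta_{\sigma,r,\nu}$.
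\end{proof}

\begin{proposition}\label{prop:exist}
Fix $d\ge0$. For each $J$ with $\dim\ka_J=d$, let $F^J\colon J'\to\Lambda^q_{L_J}$ be given. Assume that these functions satisfy Definition \ref{def:F}(1), and that each $\epsilon_JF^J$ extends to a Schwartz function on $J$. Then there is a cycle $c$ with $F_c^J=F^J$ when $\dim\ka_J=d$, and $F^J_c=0$ when $\dim\ka_J>d$.
\end{proposition}

\begin{proof}
Put $F^J=0$ for $\dim\ka_J>d$. Let $L$ be a Levi subgroup with $\dim\ka_L\ge d$, and $\Theta$ a tempered virtual character of $L$. If $L$ has an elliptic Cartan subgroup $J$, set
\[
\langle\Theta,F\rangle_L=|W(L,J)|^{-1}\int_J|\Delta_J(x)|\,\Theta(x)F^J(x)\,dx\ \in\Lambda^q_L .
\]
Otherwise set $\langle\Theta,F\rangle_L=0$. This pairing is $K$-equivariant. Since $|\Delta_J|F^J$ is $W(L,J)$-invariant,
\begin{equation}\label{eq:coef}
\langle\theta_\chi,F\rangle_L=\int_J\chi\,\epsilon_JF^J\,dx .
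\end{equation}

\medskip\noindent{\bf Step 1:} \emph{Construction of $c$.} For $\sigma\in\cP(G)$ and $r\in R_\sigma$, define
\[
\eta_{\sigma,r}(\nu)=\langle\Theta_{\sigma,r,\nu},F\rangle_{L_r}\quad\text{if }\dim V_\sigma^r\ge d,
\]
and $\eta_{\sigma,r}=0$ otherwise. By Lemma \ref{lem:compare}, (H4) and \eqref{eq:coef}, $\eta_{\sigma,r}(\nu)$ is a sum of at most $|W_\sigma|$ terms
\[
\pm\int_J\chi\,e^{\nu(H)}\,\epsilon_JF^J\,dx,\qquad\|d\chi+\rho_J\|=\|\sigma\|,
\]
with $\chi$ trivial on $\exp\ka_J$. So $\eta_{\sigma,r}$ is a Schwartz form whose seminorms decrease rapidly in $\|\sigma\|$.

Let $k\in K$ represent an element of $Z_{\sigma,r}$. It fixes the triple $(L_\sigma,\sigma,r)$, so it multiplies $\Theta_{\sigma,r}$ by a scalar. The induced character $\Ind^G_{L_r}\Theta_{\sigma,r}$ is unchanged by conjugation. It is nonzero, being a signed sum of the characters of the inequivalent summands of $\pi_{\sigma,0}$. So the scalar is $1$, and $\eta_{\sigma,r}$ is $Z_{\sigma,r}$-invariant. Thus $\eta\in\Omega^q(\widehat G)$, and Theorem \ref{thm:spectral} gives a cycle $c$ with $\widehat c=\eta$.

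\medskip\noindent{\bf Step 2:} \emph{The characters of $c$.} We claim that for all $L$ with $\dim\ka_L\ge d$ and all $\Theta$,
\begin{equation}\label{eq:claim}
\Theta(c_L)=\langle\Theta,F\rangle_L .
\end{equation}
By Lemma \ref{lem:span}, it suffices to take $\Theta=\Ind_{L_w}^L\Theta_{\sigma,w,\nu}$ with $w$ good. If $L_w=L$, conjugate the triple to one with $\sigma\in\cP(G)$ and $w\in R_\sigma$. Both sides of \eqref{eq:claim} are equivariant, so the claim follows from Lemma \ref{lem:compare} and the definition of $\eta$.

If $L_w\ne L$, then $\dim\ka_{L_w}>d$. By Corollary \ref{cor:levi} and the previous case, the left side is $\pr_L\langle\Theta_{\sigma,w,\nu},F\rangle_{L_w}=0$. The right side vanishes by (H1).

\medskip\noindent{\bf Step 3:} \emph{The orbital integrals of $c$.} If $\dim\ka_J>d$, then \eqref{eq:claim} and Corollary \ref{cor:density} give $F_c^J=0$.

Now let $\dim\ka_J=d$, and let $P$ have Levi factor $L=L_J$. By Lemma \ref{lem:descent} and what we just proved, the orbital integrals of $c_P$ vanish on the non-elliptic Cartan subgroups of $L$. So (H2) gives $\Theta(c_L)=\langle\Theta,F_c\rangle_L$, and hence $\langle\Theta,F-F_c\rangle_L=0$ for all $\Theta$. By (H4) and \eqref{eq:coef}, the integrable function $\epsilon_J(F^J-F_c^J)$ has zero Fourier transform. Therefore $F^J=F^J_c$.
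\end{proof}

Let $\cF^q_d\subseteq\cF^q(G)$ consist of the families that vanish on all $J$ with $\dim\ka_J>d$.

\begin{lemma}\label{lem:smooth}
If $F\in\cF_d^q$ and $\dim\ka_J=d$, then $\epsilon_JF^J$ extends to a Schwartz function on $J$.
\end{lemma}

\begin{proof}
Near any point, $J'$ is the complement of finitely many hyperplanes. All derivatives of $\epsilon_JF^J$ are bounded, so the function extends smoothly to the closure of each chamber. All the jumps in Definition \ref{def:F}(3) vanish, because $F^{J_\beta}=0$. Near a $\beta$-semiregular point, $\epsilon_J$ is $\sgn(t)$ times a smooth nonvanishing function. So the extensions from two adjacent chambers have the same jets at the semiregular points of their common wall. These points are dense in the wall, so the jets agree on all of it. Any two chambers that meet at a point are joined by a chain of adjacent chambers meeting at that point. Hence the extensions fit together smoothly. Rapid decrease is property (2).
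\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $F\in\cF_d^q$. By Lemma \ref{lem:smooth} and Proposition \ref{prop:exist}, there is a cycle $c$ with $F-F_c\in\cF^q_{d-1}$. Since $\cF^q_{-1}=0$, induction on $d$ proves surjectivity. A continuous bijection of Fr\'echet spaces is an isomorphism. As $b$ has closed range, $HH^q$ is the dual of $HH_q$. The stated cocycles separate the points of $HH_q$, so their span is weakly dense.
\end{proof}

\section{Cyclic cohomology and the higher index pairing}\label{sec:cyclic}

\subsection{Cyclic homology}

For $F\in\cF^q(G)$, put $(H\wedge F)^J(x)=H(x)\wedge F^J(x)$.

\begin{theorem}\label{thm:cyclic}
Connes' operator $B$ on $HH_\bullet(\cS(G))$ corresponds to $d$ on $\Omega^\bullet(\widehat G)$, and to $H\wedge$ on $\cF^\bullet=\cF^\bullet(G)$. We have
\begin{equation}\label{eq:HC}
\begin{aligned}
HC_q(\cS(G))&\cong\cF^q/(H\wedge\cF^{q-1})\oplus\bigoplus_{k\ge1}H^{q-2k}(\cF^\bullet),\\
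HP_q(\cS(G))&\cong\bigoplus_{k\in\mathbb Z}H^{q+2k}(\cF^\bullet).
\end{aligned}
\end{equation}
These are Fr\'echet spaces, and the continuous cohomology groups are their duals. The space $H^q(\cF^\bullet)$ consists of the rapidly decreasing sequences indexed by the pairs $(\sigma,r)$ such that $\dim V_\sigma^r=q$ and $Z_{\sigma,r}$ preserves the orientation of $V^r_\sigma$.
\end{theorem}

\begin{proof}
Formula \eqref{eq:hat} makes sense when $f_0$ lies in the unitalization and $q\ge1$. On $V_\sigma^r$, the constant operator $U_\sigma(r,0)$ commutes with every $\tilde f_\sigma$. So $\Tr(U_\sigma(r,0)\,\cdot\,)$ is a graded trace that commutes with $d$. It follows that $\widehat{Bc}=d\widehat c$. Thus $c\mapsto\widehat c$ is a map of mixed complexes to $(\Omega^\bullet(\widehat G),0,d)$. By Theorem \ref{thm:spectral}, it induces isomorphisms on cyclic and periodic cyclic homology \cite[\S\S2.5 and 5.1]{Lo}. This gives \eqref{eq:HC} with $\Omega^\bullet(\widehat G)$ in place of $\cF^\bullet$.

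The Schwartz de Rham complex of a vector space, augmented by integration in top degree, is exact. Take invariants and rapidly decreasing sums. This gives the last assertion, and shows that $d$ has closed range. So the cyclic complex has closed range as well, and the statement about duals follows.

It remains to identify $d$ on $\cF^\bullet$. Let $c,c'$ be cycles with $\widehat{c'}=d\widehat c$, and let $P=LN$. For every $\Theta$, the form $\nu\mapsto\Theta_\nu(H_L\wedge c_P)$ is the differential of $\nu\mapsto\Theta_\nu(c_P)$. Restriction of forms commutes with $d$. So, by Corollary \ref{cor:levi} and Lemma \ref{lem:compare}, the characters in Lemma \ref{lem:span} take the same values on $c'_P$ and on $H_L\wedge c_P$. By Corollary \ref{cor:density}, the orbital integrals agree too. Since $H_L$ is invariant under conjugation, $F_{c'}=H\wedge F_c$.
\end{proof}

\subsection{Every cocycle is a higher orbital integral}

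\begin{theorem}\label{thm:all}
Every continuous Hochschild cocycle on $\cS(G)$ is cohomologous to a finite sum $\sum\Phi_{P,D}$. Every continuous cyclic cocycle is cohomologous, in the cyclic complex, to a finite sum $\sum S^k\Phi_{P,D}$ with all $D$ closed.
\end{theorem}

\begin{proof}
Let $\varphi$ be a Hochschild cocycle of degree $q$. By Theorem \ref{thm:spectral}, there is a continuous functional $\ell$ on $\Omega^q(\widehat G)$ with $\varphi(c)=\ell(\widehat c)$ for all cycles $c$. Extend $\ell$ to rapidly decreasing families of arbitrary Schwartz forms by averaging each component over $Z_{\sigma,r}$.

Only finitely many Levi subgroups $L$ occur among the $L_r$. For such an $L$ and $\phi\in\cS(L)\otimes\Lambda_L^q$, let $\eta_L(\phi)$ be the family with components $\Theta_{\sigma,r,\nu}(\phi)$ when $L_r=L$, and $0$ otherwise. By (A4) for $L$, the map $\eta_L$ is continuous. So $D_L=\ell\circ\eta_L$ is a continuous invariant functional. Choose one $P$ for each $L$. By Lemma \ref{lem:compare}, the cocycles $\sum_L\Phi_{P,D_L}$ and $\varphi$ agree on cycles. Since $b$ has closed range, they are cohomologous.

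Suppose that $\varphi$ is cyclic. Then $B$ annihilates its Hochschild class, so $\ell$ vanishes on exact forms. As $\eta_L(H_L\wedge\phi)=d\eta_L(\phi)$, each $D_L$ is closed. So $\varphi-\sum_L\Phi_{P,D_L}$ is a cyclic cocycle with trivial Hochschild class. By Connes' exact sequence, its class lies in $S(HC^{q-2})$. Induction on $q$ finishes the proof.
\end{proof}

\subsection{The periodic theory and the pairing with $K$-theory}

Assume now that $G$ is connected. Let $T_\circ$ be a maximal torus of $K$, with Weyl group $W_K$. Then $J_\circ=Z_G(T_\circ)=T_\circ A_\circ$ is the most compact Cartan subgroup, and $W(G,J_\circ)=W_K$. Put $n=\dim A_\circ$, $\Delta=\Delta_{J_\circ}$ and $T'_\circ=T_\circ\cap J'_\circ$. For $t\in T'_\circ$, let $\Phi_t$ be the cyclic $n$-cocycle of Example \ref{ex:ST}, for a parabolic subgroup $P_\circ$ with Levi factor $L_{J_\circ}$. Let $\cE_\circ$ be the space of functions $v$ on $T'_\circ$ such that
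\[
\Delta v\in C^\infty(T_\circ),\qquad v(wt)=\det(w|_{\ka_\circ})\,v(t)\quad(w\in W_K).
\]

\begin{theorem}\label{thm:periodic}
We have $HP_{n+1}(\cS(G))=0$, and $z\mapsto(t\mapsto\langle\Phi_t,z\rangle)$ is an isomorphism from $HP_n(\cS(G))$ onto $\cE_\circ$. Hence $HP^n(\cS(G))$ is the dual of $\cE_\circ$, and the classes $[\Phi_t]$ span a weakly dense subspace of it.
\end{theorem}

\begin{proof}
The spaces $\cF_d^\bullet$ are subcomplexes of $\cF^\bullet$. By Lemma \ref{lem:smooth} and Proposition \ref{prop:exist}, the quotient $\cF^\bullet_d/\cF^\bullet_{d-1}$ is a sum over the classes of $J=T\exp\ka_J$ with $\dim\ka_J=d$. The summand for $J$ consists of the equivariant functions $F^J$ for which $\epsilon_JF^J$ is Schwartz. On $\cS(J)\otimes\Lambda^\bullet_{L_J}$, the operator $H\wedge$ is the Koszul differential of the coordinates of $\ka_J$. So the cohomology of the summand lies in degree $d$. Restriction to $T$ identifies it with the space $\cE(J)$ of equivariant functions $u\colon T\cap J'\to\Lambda^d_{L_J}$ such that $\epsilon_Ju$ is smooth on $T$.

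We claim that $\cE(J)=0$ if $d>n$. Let $t\in T\cap J'$. Since $K$ is connected, $t$ lies in a maximal torus of $K$. So the centralizer $\mathfrak g^t$ contains a Cartan subalgebra that is more compact than the Lie algebra of $J$. A Cartan subalgebra without real roots is maximally compact. Hence $J$ has a real root $\alpha$ with $\alpha(t)=1$. The reflection $s_\alpha$ has a representative in $K$ that commutes with $t$, and it acts by $-1$ on $\Lambda^d_{L_J}$. So $u(t)=0$.

Therefore the cohomology of $\cF^\bullet$ lies in degree $n$, and restriction to $T_\circ$ identifies it with $\cE(J_\circ)$. Dividing by $|\Delta|$ and pairing with $\det$ identifies $\cE(J_\circ)$ with $\cE_\circ$.

By \eqref{eq:HC}, the map $HC^n\to HH^n$ is now injective. So the cyclic class of $\Phi_t$ is determined by its values on Hochschild cycles. These values are a fixed nonzero multiple of $|\Delta(t)|^{-1}\det(F^{J_\circ}_c(t))$. Thus $\Phi_t$ corresponds to evaluation at $t$ on $\cE_\circ$, and the theorem follows.
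\end{proof}

Suppose that $n$ is even; as in \cite{ST}, one can arrange this by passing to $G\times\R$. The group $K_0(C^*_r(G))=K_0(\cS(G))$ is free abelian on classes $[Q_\lambda]$. Here $\lambda$ runs over the weights that are dominant and regular for $K$ and such that $\lambda-\rho_{J_\circ}$ is a character of $T_\circ$. By \cite[Theorem III]{ST} (see also \cite{HST,CHST}), there is a constant $C\ne0$, depending only on normalizations, such that
\begin{equation}\label{eq:ST}
\langle\Phi_t,[Q_\lambda]\rangle=\pm C\,v_\lambda(t),\qquad v_\lambda=\frac{\sum_{w\in W_K}(-1)^we^{w\lambda}}{e^{\rho_{J_\circ}}\Delta}.
\end{equation}

\begin{corollary}\label{cor:pairing}
Regard $\varphi\in HP^{\rm even}(\cS(G))$ as a functional on $\cE_\circ$. Then $\langle\varphi,[Q_\lambda]\rangle=\pm C\varphi(v_\lambda)$. A homomorphism $K_0(C^*_r(G))\to\C$ is the pairing with a continuous cyclic cocycle if and only if its values on the $[Q_\lambda]$ grow at most polynomially in $\lambda$. In that case the periodic class of the cocycle is unique.
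\end{corollary}

\begin{proof}
By Theorem \ref{thm:periodic} and \eqref{eq:ST}, the Chern character of $[Q_\lambda]$ corresponds to $\pm Cv_\lambda$. This gives the formula. It also shows that $v_\lambda\in\cE_\circ$, so the sign rule defining $\cE_\circ$ is the one obeyed by $v_\lambda$. Hence multiplication by $e^{\rho_{J_\circ}}\Delta$ identifies $\cE_\circ$ with the $W_K$-anti-invariant elements of $e^{\rho_{J_\circ}}C^\infty(T_\circ)$. By Fourier series, $\cE_\circ$ is the space of sums $\sum a_\lambda v_\lambda$ with rapidly decreasing coefficients. Its dual is the space of sequences of polynomial growth.
\end{proof}

\appendix

\section{Homology of algebras of invariant Schwartz functions}

Let $W$ be a finite reflection group on a Euclidean space $V$. Let $r$ be an orthogonal map with $r^2=1$ that normalizes $W$ and fixes a $W$-regular vector. Put
\[
V_1=V^r,\quad W_1=Z_W(r),\quad\cZ=\C[V]^W,\quad\cB=\cS(V)^W,\quad\cB_1=\cS(V_1)^{W_1}.
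\]
Choose basic invariants $p_1,\dots,p_m$ of $W$, each even or odd under $r$. By Springer's theorem \cite[\S6]{Sp}, $W_1$ is a reflection group on $V_1$, and the even $p_i$ restrict to basic invariants of $W_1$. So $\cZ_1=\C[V_1]^{W_1}$ is the quotient of $\cZ$ by the odd $p_i$. We also use Hadamard's lemma: a Schwartz function that vanishes on a hyperplane is the product of the defining linear form and a Schwartz function.

\begin{lemma}\label{lem:koszul}
\begin{enumerate}
\item Multiplication $\cB\otimes_\cZ\C[V]\to\cS(V)$ is bijective.
\item The Koszul complex of the odd $p_i$ on $\cB$, augmented by restriction $\cB\to\cB_1$, is exact.
\item $\Omega^\bullet(V_1)^{W_1}$ is the exterior algebra over $\cB_1$ on the differentials of the even $p_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varpi$ be the product of the linear forms that define the reflecting hyperplanes. Put $\partial\phi=\varpi^{-1}\sum_w\det(w)\,w\phi$. By Hadamard's lemma, $\partial$ maps $\cS(V)$ to $\cB$. The module $\C[V]$ is free over $\cZ$, and the $\cZ$-bilinear pairing $\partial(\phi\psi)$ on it is perfect \cite{De}. Let $h_k$ and $h_k^*$ be dual bases. Then
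\[
\phi=\sum_kh_k\,\partial(h_k^*\phi)
\]
for every polynomial $\phi$. At a regular point, both sides depend only on the values of $\phi$ on one $W$-orbit. So the identity holds for Schwartz functions too. It follows that $\phi\mapsto\sum_k\partial(h_k^*\phi)\otimes h_k$ is inverse to multiplication.

(2) The Koszul homology is $\Tor^\cZ_k(\cB,\cZ_1)$. The modules $\C[V_1]$ over $\cZ_1$ and $\C[V]$ over $\cZ$ are free. Hence, by (1),
\[
\Tor^\cZ_k(\cB,\cZ_1)\otimes_{\cZ_1}\C[V_1]=\Tor_k^\cZ(\cB,\C[V_1])=\Tor^{\C[V]}_k(\cS(V),\C[V_1]).
\]
The last group is the Koszul homology on $\cS(V)$ of the linear coordinates that vanish on $V_1$. By Hadamard's lemma, it is $\cS(V_1)$ for $k=0$ and zero for $k>0$. So the higher Koszul homology on $\cB$ vanishes. By (1) for $W_1$, the restriction map $\cB\otimes_\cZ\cZ_1\to\cB_1$ becomes bijective after tensoring with the nonzero free module $\C[V_1]$. Hence it is bijective.

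(3) By (1) for $W_1$, the Schwartz forms on $V_1$ are obtained from the polynomial forms by tensoring with $\cB_1$ over $\cZ_1$. Take invariants, and apply Solomon's theorem \cite{So} that the invariant polynomial forms are the exterior algebra on the differentials of the basic invariants.
\end{proof}

Let $\cB_r$ be $\cB$ with the bimodule structure $\phi\cdot\psi\cdot\phi'=r(\phi)\psi\phi'$.

\begin{proposition}\label{prop:HKR}
The map
\[
\phi_0\otimes\dots\otimes\phi_q\longmapsto\frac1{q!}\,\phi_0\,d\phi_1\wedge\dots\wedge d\phi_q\big|_{V_1}
\]
is a quasi-isomorphism from $C_\bullet(\cB,\cB_r)$ to $\Omega^\bullet(V_1)^{W_1}$ with zero differential.
\end{proposition}

\begin{proof}
Let $\widetilde\cB=\cB\oplus\cZ$. The map extends to $C_\bullet(\widetilde\cB,\cB_r)$ by the same formula. It vanishes on boundaries because $r(\phi)=\phi$ on $V_1$. The algebra $\cB$ has a splitting, by the construction in Step 1 of Section \ref{subsec:proof}. So by Lemma \ref{lem:wod} we may work with $\widetilde\cB$.

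For a Fr\'echet $\widetilde\cB$-bimodule $\cM$, let $\Kos(\cM)=\cM\otimes\Lambda^\bullet\C^m$ be the Koszul complex of the commuting operators $\psi\mapsto\psi p_i-p_i\psi$. Antisymmetrization defines a natural chain map \cite[\S1.3]{Lo}
\[
\varepsilon\colon\Kos(\cM)\to C_\bullet(\widetilde\cB,\cM),\qquad\psi\otimes e_{i_1}\wedge\dots\wedge e_{i_q}\mapsto\sum_{\tau\in S_q}\sgn(\tau)\,\psi\otimes p_{i_{\tau(1)}}\otimes\dots\otimes p_{i_{\tau(q)}} .
\]
We claim that $\varepsilon$ is a quasi-isomorphism for $\cM=\cB_r$.

Let $\cM_0=\cB\hot\cB=\cS(V\times V)^{W\times W}$, with the structure
\[
(\phi\cdot\psi\cdot\phi')(x,y)=\phi(rx)\,\psi(x,y)\,\phi'(y).
\]
Apply Lemma \ref{lem:koszul}(2) to the group $W\times W$ and the involution that exchanges the two factors. It shows that the Koszul complex of the functions $p_i(x)-p_i(y)$ is a finite resolution of $\cB_r$ by finite sums of copies of $\cM_0$. The functors $\Kos$ and $C_\bullet(\widetilde\cB,\cdot)$ are exact, the second because $\cB$ is nuclear. So it suffices to prove the claim for $\cM_0$.

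After the substitution $x\mapsto rx$, the complex $\Kos(\cM_0)$ is, up to sign, the Koszul complex just considered. By Lemma \ref{lem:wod}, $C_\bullet(\widetilde\cB,\cM_0)$ has the same homology as $C_\bullet(\cB,\cM_0)$. After the same substitution, the latter is the bar resolution of $\cB$, which the splitting contracts. Both complexes therefore have homology only in degree zero, and in both it is identified with $\cB$ by $\psi\mapsto\psi(ry,y)$. As $\varepsilon$ is the identity in degree zero, the claim follows.

In $\Kos(\cB_r)$, the $i$-th operator is $0$ if $p_i$ is even, and is multiplication by $2p_i$ if $p_i$ is odd. By Lemma \ref{lem:koszul}(2), the homology is the exterior algebra over $\cB_1$ on the $e_i$ with $p_i$ even. The composite of $\varepsilon$ with our map sends $\psi\otimes e_{i_1}\wedge\dots\wedge e_{i_q}$ to $\psi\,dp_{i_1}\wedge\dots\wedge dp_{i_q}|_{V_1}$. By Lemma \ref{lem:koszul}(3), this is an isomorphism on homology.
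\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar75} J. Arthur, A theorem on the Schwartz space of a reductive Lie group, \emph{Proc. Nat. Acad. Sci. U.S.A.} 72 (1975), 4718--4719.

\bibitem{ArInt} J. Arthur, Intertwining operators and residues I. Weighted characters, \emph{J. Funct. Anal.} 84 (1989), 19--84.

\bibitem{ArEll} J. Arthur, On elliptic tempered characters, \emph{Acta Math.} 171 (1993), 73--138.

\bibitem{ArFT} J. Arthur, On the Fourier transforms of weighted orbital integrals, \emph{J. Reine Angew. Math.} 452 (1994), 163--217.

\bibitem{ArPW} J. Arthur, The trace Paley Wiener theorem for Schwartz functions, \emph{Contemp. Math.} 177 (1994), 171--180.

\bibitem{BB} P. Blanc and J.-L. Brylinski, Cyclic homology and the Selberg principle, \emph{J. Funct. Anal.} 109 (1992), 289--330.

\bibitem{Bo} A. Bouaziz, Int\'egrales orbitales sur les groupes de Lie r\'eductifs, \emph{Ann. Sci. \'Ecole Norm. Sup.} 27 (1994), 573--609.

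\bibitem{CHST} P. Clare, N. Higson, Y. Song and X. Tang, On the Connes--Kasparov isomorphism, I, arXiv:2202.02855.

\bibitem{Co} A. Connes, Noncommutative differential geometry, \emph{Publ. Math. IH\'ES} 62 (1985).

\bibitem{De} M. Demazure, Invariants sym\'etriques entiers des groupes de Weyl et torsion, \emph{Invent. Math.} 21 (1973), 287--301.

\bibitem{HC66} Harish-Chandra, Discrete series for semisimple Lie groups II, \emph{Acta Math.} 116 (1966), 1--111.

\bibitem{HC75} Harish-Chandra, Harmonic analysis on real reductive groups I, \emph{J. Funct. Anal.} 19 (1975), 104--204.

\bibitem{HST} P. Hochs, Y. Song and X. Tang, An index theorem for higher orbital integrals, arXiv:2005.06119.

\bibitem{KnC} A. W. Knapp, Commutativity of intertwining operators for semisimple groups, \emph{Compositio Math.} 46 (1982), 33--84.

\bibitem{Kn} A. W. Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press, 1986.

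\bibitem{KS} A. W. Knapp and E. M. Stein, Intertwining operators for semisimple groups II, \emph{Invent. Math.} 60 (1980), 9--84.

\bibitem{KZ} A. W. Knapp and G. J. Zuckerman, Classification of irreducible tempered representations of semisimple groups, \emph{Ann. of Math.} 116 (1982), 389--501.

\bibitem{Lo} J.-L. Loday, \emph{Cyclic Homology}, 2nd edition, Springer, 1998.

\bibitem{Ni} V. Nistor, Higher orbital integrals, Shalika germs, and the Hochschild homology of Hecke algebras, \emph{Int. J. Math. Math. Sci.} 26 (2001), 129--160.

\bibitem{Sh} D. Shelstad, Characters and inner forms of a quasi-split group over $\R$, \emph{Compositio Math.} 39 (1979), 11--45.

\bibitem{Sol} M. Solleveld, Hochschild homology of reductive $p$-adic groups, arXiv:2203.06435.

\bibitem{So} L. Solomon, Invariants of finite reflection groups, \emph{Nagoya Math. J.} 22 (1963), 57--64.

\bibitem{ST} Y. Song and X. Tang, Higher orbit integrals, cyclic cocycles, and $K$-theory of reduced group $C^*$-algebra, arXiv:1910.00175.

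\bibitem{Sp} T. A. Springer, Regular elements of finite reflection groups, \emph{Invent. Math.} 25 (1974), 159--198.

\bibitem{Vo} D. A. Vogan, \emph{Representations of Real Reductive Lie Groups}, Birkh\"auser, 1981.

\bibitem{Wa87} A. Wassermann, Une d\'emonstration de la conjecture de Connes--Kasparov pour les groupes de Lie lin\'eaires connexes r\'eductifs, \emph{C. R. Acad. Sci. Paris S\'er. I} 304 (1987), 559--562.

\bibitem{Wa88} A. Wassermann, Cyclic cohomology of algebras of smooth functions on orbifolds, in \emph{Operator Algebras and Applications, Vol. 1}, London Math. Soc. Lecture Note Ser. 135, 1988, 229--244.

\bibitem{Wo} M. Wodzicki, Excision in cyclic homology and in rational algebraic $K$-theory, \emph{Ann. of Math.} 129 (1989), 591--639.

\end{thebibliography}

\end{document}
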